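# Algebraicity of Kuranishi spaces of torsors on Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be a holomorphic torsor under a linear algebraic group on a compact complex manifold $X$. The dg Lie algebra $\mathbf R\Gamma(X,\operatorname{ad}P)$ determines the base of the versal deformation of $P$, and gives its equations as power series.

We prove that if $X$ is Kähler, this base is always the germ of an algebraic scheme. Nothing is assumed about the stability or the Chern classes of $P$, or about the algebraic dimension of $X$. In particular, moduli spaces of stable bundles on compact Kähler manifolds have only algebraic singularities.

## 1. Introduction

**1.1.** Let $X$ be a compact connected complex manifold, $G$ a linear algebraic group and $P$ a holomorphic $G$-torsor on $X$. Deformations of $P$ with $X$ fixed are governed locally by the sheaf $\operatorname{ad}P$. By descent of Deligne groupoids [H], they are governed globally by the dg Lie algebra
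$$\mathfrak g_P=\mathbf R\Gamma(X,\operatorname{ad}P)\simeq\Omega^{0,*}(X,\operatorname{ad}P).$$
This is the analytic form of Problem 3 of [H, §5]. The hull $R_P$ of the problem is the completed local ring of an analytic germ, the Kuranishi space of $P$ [GM2].

One would like to know which rings arise in this way. An analytic germ need not be algebraic. Whitney's example [W] is
$$xy\,(y-x)\,\bigl(y-(3+t)x\bigr)\,\bigl(y-(3+e^t)x\bigr)=0,$$
where two cross-ratios satisfy a transcendental relation along the $t$-axis.

If $X$ is projective, the torsors form an algebraic stack, so $R_P$ is algebraic. Vakil [Va] showed, for many projective moduli problems, that all singularities of finite type over $\mathbb Z$ occur up to smooth factors. If $X$ is only Kähler, there is in general no algebraic moduli stack; already $\operatorname{Pic}^0(X)$ need not be algebraic. The results known to us in this case come from formality. They give quadratic equations for flat unitary bundles [GM1, N] and for hyperholomorphic bundles [Ve].

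Our result is the following.

*Let $X$ be a compact Kähler manifold and $G$ a linear algebraic group. Then the Kuranishi space of every holomorphic $G$-torsor on $X$, with its possibly non-reduced structure, is the germ of a scheme of finite type over $\mathbb C$.*

The statement is local, but the proof is global. A relation of Whitney's kind would propagate along the moduli stack of torsors, and we show that this stack has enough compactness to rule it out.

**1.2. Plan of the paper.** In Section 2 we give a sufficient condition for a germ to be algebraic, in terms of the jets at nearby points. In Section 3 we bound the spectrum of the Dolbeault Laplacian uniformly on a class of bundles. In Section 4 we deduce that the corresponding torsors all occur over a compact subset of one finite-dimensional family. The main Theorem 5.1 is proven in Section 5, and Section 6 contains applications.

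Several ideas come from earlier work. Section 2 extends the algebraization of isolated singularities by Artin [A2] and Elkik [E], using Popescu's theorem [P] and the homotopy method of Thom and Mather. Almost holomorphic line bundles on Kähler manifolds were studied by Laeng [L], and the spectral gap argument follows Borthwick–Uribe [BU]. Boundedness questions for sheaves on Kähler manifolds were studied by Toma [T]. The description of sheaves by superconnections is due to Block [Bl]. Lemma 5.2.1 is a variant of the argument of Siegel [S] and Andreotti [An].

**1.3. Notations.** Complex spaces need not be reduced. A germ, or its completed local ring, is *algebraic* if it comes from a point of a scheme of finite type over $\mathbb C$. Analytic germs with isomorphic completions are isomorphic [A1], so the two notions agree.

If $R[[u_1,\dots,u_m]]$ is algebraic, then so is $R$. Indeed, divide by regular functions congruent to the $u_i$ modulo the square of the maximal ideal.

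$\mathbb P(E)$ is the bundle of hyperplanes in $E$, so that $\mathcal O(1)$ has direct image $E$.

## 2. Jets and algebraic germs

**2.1. Strata.** Let $Z$ be a complex space, given near a point by $F=(F_1,\dots,F_k)$ with $F_j\in\mathcal O=\mathbb C\{z_1,\dots,z_n\}$. Put $I=(F)$ and $R=\mathcal O/I$. The coherent sheaf $\mathcal T^1_Z$ of first-order deformations has stalk
$$T=\operatorname{Hom}_R(I/I^2,R)\Big/\sum R\,\partial_iF\ \subset\ M=R^k\Big/\sum R\,\partial_iF .$$

By [Siu] there is a locally finite family of irreducible analytic subsets of $Z$ whose branches at each point correspond to the associated primes of the stalk of $\mathcal T^1_Z$. We call these subsets the *strata* of $Z$. The strata of $Z\times\mathbb C^m$ are the sets $\Sigma\times\mathbb C^m$, where $\Sigma$ is a stratum of $Z$.

**2.2. Moduli of jets.** Let $\Sigma$ be a stratum and let $\nu\ge1$. The algebras $\mathcal O_{Z,z}/\mathfrak m_z^\nu$, $z\in\Sigma$, are the fibres of a coherent sheaf of algebras on $\Sigma$. It is locally free, of rank $d$ say, on a dense Zariski open subset of $\Sigma_{\rm reg}$. The structure constants give an equivariant holomorphic map from its frame bundle to $\operatorname{Hom}(\mathbb C^d\otimes\mathbb C^d,\mathbb C^d)$.

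Let $Y$ be the Zariski closure of the image. It is an irreducible $GL_d$-variety, and it is determined by any non-empty open part of $\Sigma$.

By Rosenlicht's theorem [R] and generic smoothness, there are a smooth dense invariant open set $Y^\circ\subset Y$ and an invariant morphism $q:Y^\circ\to\mathbb C^N$ such that $\ker dq$ is everywhere the tangent space to the orbit. We fix this choice once for each variety $Y$.

Applying $q$ to the structure constants gives a meromorphic map
$$\varphi_{\Sigma,\nu}:\Sigma\dashrightarrow\mathbb P^N .$$
To see that it is meromorphic, work locally on the normalization of $\Sigma$ and use sections which form a basis generically.

We call $\Sigma$ *tame* if, for every $\nu$, the generic rank of $\varphi_{\Sigma,\nu}$ equals the dimension of the Zariski closure of its image.

**2.3. Proposition.** *If all strata passing through $z$ are tame, then the germ $(Z,z)$ is algebraic.*

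*Proof.* We keep the notation of 2.1. Let $\Omega$ be the module of abstract Kähler differentials of $\mathcal O$ over $\mathbb C$. By [P], $\mathcal O$ is a filtered colimit of smooth $\mathbb C$-algebras, so $\Omega$ is flat.

Let $e\in M\otimes\Omega$ be the class of $dF$. A relation $\sum a_jF_j=0$ gives $\sum a_j\,dF_j\equiv0$ modulo $I$. Hence, by flatness, $e\in T\otimes\Omega$. We show that $e=0$, and then that this implies algebraicity.

*Step 1.* Let $\mathfrak p\subset\mathcal O$ be an associated prime of $T$, and let $\Sigma$ be the corresponding stratum. Let $L$ be the residue field of $\mathfrak p$, with projection $f\mapsto\bar f$. Put $Q=L[[u_1,\dots,u_n]]$ and $Q_\nu=Q/(u)^\nu$. These are $\mathcal O$-algebras through the Taylor map
$$\tau f=\sum_\alpha\overline{\partial^\alpha f}\,u^\alpha/\alpha! .$$
Any $\mathbb C$-derivation $\theta:\mathcal O\to L$ lifts to a derivation $\mathcal O\to Q$, namely
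$$\theta^\sharp f=\sum_\alpha\theta(\partial^\alpha f)\,u^\alpha/\alpha! .$$
We claim that
$$\theta^\sharp F=0\quad\text{in }M\otimes Q_\nu. \tag{1}$$

This is clear for the derivations $f\mapsto\overline{\partial_if}$, so we may subtract $L$-linear combinations of them from $\theta$. By generic smoothness of $\Sigma$ they span $\operatorname{Hom}(\mathfrak p/\mathfrak p^2,L)$. Thus we may assume that $\theta(\mathfrak p)=0$, so that $\theta$ induces a derivation $D$ of $L$.

The algebra $J=Q_\nu/(\tau F)$ is the generic fibre of the sheaf of 2.2. Its structure constants in some basis form a point $c\in Y^\circ(L)$, and $q(c)$ is the germ of $\varphi_{\Sigma,\nu}$.

Tameness says that every derivation $\mathbb C(q(c))\to L$ is the restriction of a meromorphic vector field on the branch $\mathfrak p$. Such a field is a combination of the $\partial_i$. Subtracting it, we may assume that $Dq(c)=0$.

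Now $D(c)$ is tangent to the orbit of $c$. This means that
$$D(c)(a,b)=\gamma(ab)-\gamma(a)b-a\gamma(b)$$
for some $\gamma\in\operatorname{End}_L(J)$. Let $D$ act on $J$ through the coordinates in the chosen basis. Then $\widetilde D=D-\gamma$ is a derivation of $J$ extending $D$. Applying it to the equation $\tau F=0$ gives
$$\theta^\sharp F+\sum_i\tau(\partial_iF)\,\widetilde D(u_i)=0\quad\text{in }J^k,$$
which proves (1).

*Step 2.* By induction on the order in $u$, every derivation $\mathcal O\to Q_\nu$ is a $Q_\nu$-linear combination of derivations $\theta^\sharp$. The module $Q_\nu\otimes\Omega$ is flat over a local artinian ring, hence free, and its coordinates are derivations. So (1) shows that $e$ maps to zero in $M\otimes Q_\nu\otimes\Omega$.

The map $\mathcal O_{\mathfrak p}\to Q$ sends a regular system of parameters to elements with independent linear terms, so it is faithfully flat. By Krull's intersection theorem, the largest finite length submodule of $T_{\mathfrak p}$ therefore injects into $M\otimes Q_\nu$ for large $\nu$. It follows that for large $\nu$ the kernel of
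$$T\longrightarrow\bigoplus_{\mathfrak p\in\operatorname{Ass}T}M\otimes Q_\nu$$
has no associated primes, and so is zero. Since $\Omega$ is flat, $e=0$.

*Step 3.* Choose a smooth algebra $B$, a map $\sigma:B\to\mathcal O$ and $\widetilde F\in B^k$ such that $\sigma\widetilde F=F$ and $d\widetilde F=0$ in $M\otimes_B\Omega_B$. After localizing, $B$ has étale coordinates $y$.

Consider the Jacobian matrices $H=\partial\widetilde F/\partial y$ and $C=\partial\sigma(y)/\partial z$, so that $\partial F/\partial z=\sigma(H)C$. The vanishing of $d\widetilde F$ means that
$$\sigma(H)(1-CA)\equiv0\pmod I$$
for some matrix $A$ over $\mathcal O$.

Factor $\sigma$ through a map $\sigma':B'\to\mathcal O$, with $B'$ smooth, so that $1-CA=\sigma'(W)$ for a matrix $W$ satisfying $HW\equiv0$ modulo $(\widetilde F)B'$. Choose étale coordinates $y'$ on $\operatorname{Spec}B'$ centred at the image of the origin. Define $\sigma_\lambda:B'\to\mathcal O$ by
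$$\sigma_\lambda(y')=(1-\lambda)\,\sigma'(y')+\lambda\cdot(\text{linear part of }\sigma'(y')).$$
This is holomorphic in $(z,\lambda)$ near $\{0\}\times[0,1]$.

Put $F_\lambda=\sigma_\lambda\widetilde F$ and $C_\lambda=\partial\sigma_\lambda(y)/\partial z$. The matrix $C_\lambda A+\sigma_\lambda(W)$ equals $1$ at $z=0$. Hence we can write
$$\partial_\lambda\sigma_\lambda(y)=(C_\lambda A+\sigma_\lambda(W))\,v,\qquad v|_{z=0}=0 .$$
Multiplying by $\sigma_\lambda(H)$ gives
$$\partial_\lambda F_\lambda\equiv(\partial F_\lambda/\partial z)\,Av\pmod{F_\lambda}.$$

So the vector field $\partial_\lambda-\sum(Av)_i\partial_i$ preserves the ideal $(F_\lambda)$ and is tangent to the $\lambda$-axis. Its flow identifies $(Z,z)$ with the germ $\{\sigma_1\widetilde F=0\}$. The functions $\sigma_1\widetilde F$ are regular on an étale neighbourhood of $0\in\mathbb A^n$, so this germ is algebraic. ∎

## 3. A uniform spectral bound

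From now on $(X,\omega)$ is a compact connected Kähler manifold of dimension $n$.

**3.1. Definition.** For $\xi\in H^*(X,\mathbb Q)$ and $a>0$, let $\mathcal B(\xi,a)$ be the class of holomorphic vector bundles $E$ such that $\operatorname{ch}E=\xi$ and $2\pi c_1(\mathcal O(1))+a[\omega]$ is a Kähler class on $\mathbb P(E)$.

Every bundle $E$ belongs to $\mathcal B(\operatorname{ch}E,a)$ for large $a$. Fix $\mathcal B=\mathcal B(\xi,a)$, and let $r$ be the rank. All constants in this section are independent of $E\in\mathcal B$.

**3.2. Lemma.** *Each $E\in\mathcal B$ has a Hermitian metric such that the curvature of $E\otimes K_X^{-1}$ is at least $-C\omega\otimes\mathrm{id}$ in the sense of Nakano.*

*Proof.* The bundle $\mathcal O(1)$ has a metric of curvature $>-a\omega$. Over a ball on which $\omega=i\partial\bar\partial\psi$, the metric of $\mathcal O(r+1)$ multiplied by $e^{-(r+1)a\psi}$ is positive.

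For a proper submersion with Kähler total space and a semipositive line bundle $\mathcal L$, the direct image of $K_{\rm rel}\otimes\mathcal L$ is Nakano semipositive in the $L^2$ metric [Be, Thm. 1.2]. Here the direct image is $E\otimes\det E$. So this bundle has a metric of curvature at least $-(r+1)a\,\omega\otimes\mathrm{id}$.

Finally, give $\det E$ a metric with harmonic curvature. This curvature depends only on $\xi$. ∎

We fix these metrics. Let $H_\lambda(E)\subset\Omega^{0,*}(X,E)$ be the sum of the eigenspaces of the Dolbeault Laplacian with eigenvalues at most $\lambda$.

**3.3. Proposition.** *For every $\lambda$, the dimension of $H_\lambda(E)$ is bounded on $\mathcal B$.*

The proof occupies the rest of the section.

**3.3.1. A spectral gap.** The integral classes form a cocompact lattice in $H^2(X,\mathbb R)$. So there are smooth Hermitian line bundles $L_k$ with unitary connections of curvature $k\omega+\eta_k$, where the $\eta_k$ form a bounded set of harmonic forms. Let $\bar\partial_k$ be the $(0,1)$-part of the connection on $E\otimes L_k$, and put $D_k=\bar\partial_k+\bar\partial_k^*$.

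The Bochner–Kodaira–Nakano identity holds for any unitary connection, and involves the $(1,1)$-part of its curvature. The operator $\bar\partial_k^2$ is multiplication by a bounded form. Hence, by 3.2, for large $k$ we have $D_k^2\ge k/2$ on $(0,q)$-forms with $q$ odd.

Therefore $\dim\ker D_k$ equals the index $d_k$, which depends only on $\xi$ and $k$ by the index theorem. The non-zero spectrum of $D_k^2$ on even forms is also at least $k/2$. If $\Pi$ is the orthogonal projection onto $\ker D_k$, then every smooth section $s$ of $E\otimes L_k$ satisfies
$$\|(1-\Pi)s\|^2\le\tfrac2k\,\|\bar\partial_ks\|^2. \tag{2}$$

**3.3.2. Degree zero.** There are smooth sections $\sigma_y$ of $L_k$, depending measurably on $y\in X$, such that for all $x\in X$
$$C^{-1}\le k^n\!\int_X|\sigma_y(x)|^2dy\le C,\qquad k^n\!\int_X|\bar\partial_k\sigma_y(x)|^2dy\le C. \tag{3}$$

Indeed, on a coordinate ball $L_k$ has a frame of squared norm $e^{-k\psi}$ in which $\bar\partial_k-\bar\partial$ is bounded. Take $\sigma_y=\chi(z-y)e^{kp_y}$ in this frame. Here $\chi$ is a fixed cut-off function, and $p_y$ is a holomorphic quadratic polynomial such that $\psi-2\operatorname{Re}p_y$ is comparable to $|z-y|^2$.

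Let $s_1,\dots,s_m$ be orthonormal sections in $H_\lambda(E)$. By (2) and (3),
$$k^n\!\int\|(1-\Pi)(s_j\sigma_y)\|^2dy\le4C(\lambda+1)/k .$$
Fix $k$ so large that the right-hand side is at most $1/(2C)$. Then
$$k^n\!\int\|\Pi(s_j\sigma_y)\|^2dy\ge1/(2C).$$
On the other hand, for a unit vector $f\in\ker D_k$, Bessel's inequality and (3) give
$$k^n\!\int\sum_j|\langle s_j\sigma_y,f\rangle|^2dy\le C .$$
Summing over an orthonormal basis of $\ker D_k$, we get $m\le2C^2d_k$.

**3.3.3. Local holomorphic sections.** Let $U'\Subset U$ be open subsets of $X$ and let $\varepsilon>0$. We claim that $\|s\|_{U'}\le\varepsilon\|s\|_U$ on a subspace of bounded codimension in the space of $L^2$ holomorphic sections of $E|_U$.

Take a cut-off function $\chi$ supported in $U$ and equal to $1$ on $U'$. If $\chi s$ is orthogonal to the sections in $H_\mu(E)$, then
$$\|s\|_{U'}\le\mu^{-1/2}\|\bar\partial\chi\cdot s\| .$$
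It remains to take $\mu$ large and apply 3.3.2.

**3.3.4. All degrees.** For small $\rho$, cover $X$ by coordinate balls $U_j$ of radius $\rho$ with bounded multiplicity. Choose a subordinate partition of unity with $|d\chi_j|\le C/\rho$.

Apply Hörmander's theorem [D, VIII.6] with the weight $|z-z_j|^2/\rho^2$, using 3.2. On any intersection of the balls, a $\bar\partial$-closed $E$-valued form $\beta$ of positive degree then has a primitive of norm at most $C\rho\|\beta\|$. We always take the primitive of minimal norm. Here $C$ is independent of $\rho$.

Let $\alpha\in H_\lambda(E)$ be closed of degree $q\ge1$. Construct Čech $p$-cochains $u^p$, for $0\le p<q$, with
$$\bar\partial u^0=\alpha,\qquad\bar\partial u^p=\delta u^{p-1},\qquad\|u^p\|\le C\rho^{p+1}\|\alpha\| .$$
The cochain $s=\delta u^{q-1}$ is holomorphic and depends linearly on $\alpha$.

For a $p$-cochain $w$ put
$$\Phi(w)=\sum\chi_{j_0}\,\bar\partial\chi_{j_1}\wedge\dots\wedge\bar\partial\chi_{j_p}\wedge w_{j_0\dots j_p}.$$
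Then $\bar\partial\Phi(w)=\Phi(\delta w)+(-1)^p\Phi(\bar\partial w)$. It follows that
$$\alpha=\bar\partial v\pm\Phi(s),\qquad v=\sum\pm\Phi(u^p),\qquad\|v\|\le C\rho\|\alpha\| .$$
Pairing with $\alpha$ gives $\|\alpha\|\le C\rho\sqrt\lambda\,\|\alpha\|+\|\Phi(s)\|$. Fix $\rho$ with $C\rho\sqrt\lambda\le1/2$.

The form $\Phi(s)$ involves the components of $s$ only on compact subsets of their domains. By 3.3.3, a bounded number of linear conditions on $\alpha$ ensures that $\|\Phi(s)\|\le\|\alpha\|/4$, and hence that $\alpha=0$.

So the cocycles of the complex $H_\lambda(E)$ form a space of bounded dimension. The whole complex has at most twice that dimension. Proposition 3.3 is proven. ∎

## 4. Superconnections and bounded families

The bundles of $\mathcal B$ may degenerate to objects which are not bundles. We obtain limits by passing to a larger class of Maurer–Cartan elements.

**4.1. Cohesive modules.** A *cohesive module* on a complex manifold is a $\mathbb Z$-graded smooth vector bundle $V$ of finite rank with a flat superconnection. The latter is an operator $\mathbb A$ of total degree $1$ on $\Omega^{0,*}(V)$ which satisfies the Leibniz rule for $\bar\partial$ and has square zero. Its component $v_0:V\to V$ makes each fibre a complex. We use two facts [Bl, §4], [BSW, Ch. 5–6].

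(B1) Locally, a cohesive module is isomorphic to the Dolbeault complex of a bounded complex of holomorphic vector bundles.

(B2) On a compact manifold, every coherent sheaf is *represented* by a cohesive module. That is, it is the only cohomology sheaf of that module, placed in degree $0$.

A smooth bundle $U$ with a $(0,1)$-connection $\nabla$ gives a contractible cohesive module $N(U)$. It consists of two copies of $U$ in adjacent degrees, with
$$\mathbb A(u,u')=(\nabla u-\nabla^2u',\ u-\nabla u'),\qquad\text{and contraction}\quad\kappa(u,u')=(u',0).$$

Suppose that the fibres of a cohesive module have cohomology only in degree $0$. Splitting off the lowest and highest terms one at a time, we see that it is the sum of a holomorphic vector bundle and of modules $N(U)$. The same holds in families, including those over artinian rings. So such a module has the same deformations as the bundle it represents.

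**4.2. Proposition.** *There are finitely many graded bundles on $X$, and on each a set of flat superconnections compact in the $C^\infty$ topology, such that every $E\in\mathcal B$ is represented by one of these superconnections.*

*Proof.* Let $\mathcal K$ be a cohesive module on $X\times X$ representing the structure sheaf of the diagonal. Suppose that it lies in degrees $>b$.

Starting from the top degree, add modules $N(U)$ so as to make each term a trivial bundle. This takes infinitely many steps, but below degree $b$ all choices can be made $2$-periodic. We obtain a graded vector space $K$, bounded above and finite-dimensional in each degree, with a flat superconnection $\bar\partial+\theta$ on $X\times X$. By periodicity, $\theta$ and each of its derivatives are bounded uniformly in the degree.

Consider
$$\mathcal C=\Omega^{0,*}(X\times X,\ p_1^*E\otimes K),\qquad d=\bar\partial_1+\bar\partial_2+\theta .$$
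As a complex of sheaves on the second factor, it computes $\mathbf Rp_{2*}(p_1^*E\otimes\mathcal O_\Delta)=E$.

Hodge theory in the first variable contracts $(\mathcal C,\bar\partial_1+\bar\partial_2)$ onto $\Omega^{0,*}(X,V)$, where $V=H_\lambda(E)\otimes K$. Let $\iota$, $\pi$ and $h$ be the inclusion, projection and homotopy. In $L^2$ we have $\|h\|\le\lambda^{-1/2}$.

Fix $\lambda>4\sup|\theta|^2$. For each point $y$ of the second factor, $1+h\theta$ is then invertible on $L^2$. The inverse and each of its $y$-derivatives are bounded independently of $E$. The inverse preserves smooth sections, since $h$ gains one derivative.

The homological perturbation lemma [C] now shows that
$$\mathbb A_E=\bar\partial_1+\bar\partial_2+\pi\theta(1+h\theta)^{-1}\iota$$
is a flat superconnection on $V$. It is a deformation retract of $\mathcal C$ through the $\Omega^{0,*}_X$-linear maps
$$\iota'=(1+h\theta)^{-1}\iota,\qquad\pi'=\pi(1+\theta h)^{-1}.$$

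By 3.3 there are finitely many possibilities for the graded dimension of $H_\lambda(E)$. In orthonormal bases the coefficients of $\mathbb A_E$ are bounded in $C^\infty$. So the $\mathbb A_E$ lie in finitely many sets whose closures are compact for degreewise $C^\infty$ convergence.

It remains to make $V$ of finite rank. In degrees $\le b$ the complex $\mathcal C$ involves only the modules $N(U)$. In these degrees the fibres of $V$ are therefore contracted by the uniformly bounded operators $\pi'\kappa\iota'$. So the fibres are exact in degrees $\le b$ for every $\mathbb A$ in the closures. By semicontinuity, the rank of $v_0$ on $V^b$ is locally constant in $y$ and in $\mathbb A$.

Put $V''=V^{\le b}\oplus v_0V^b$. Since $\mathbb A^2=0$, the submodule $\Omega^{0,*}(V'')$ is stable under $\mathbb A$. Its fibres are exact, so it is acyclic. Thus $V/V''$ is a cohesive module with the same cohomology sheaves as $V$.

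Near a given $\mathbb A$ we identify $V/V''$ with one fixed complementary bundle. The quotient superconnection then depends continuously on $\mathbb A$. Finitely many compact neighbourhoods of this kind cover the closures. ∎

**4.3. Kuranishi families.** Let $(V,\mathbb A)$ be a cohesive module on $X$. The dg Lie algebra $\mathfrak g=\Omega^{0,*}(X,\operatorname{End}V)$, with $d=[\mathbb A,\cdot\,]$, is an elliptic complex. So Kuranishi's construction [K, GM2] applies. The small solutions $\alpha\in\mathfrak g^1$ of
$$d\alpha+\alpha^2=0,\qquad d^*\alpha=0$$
form a finite-dimensional complex space, carrying a holomorphic family of superconnections $\mathbb A+\alpha$.

For small $\alpha$, the operator $d^*(d+[\alpha,\cdot\,])$ is invertible on $d^*\mathfrak g^1$. This has the two usual consequences.

(K1) By the implicit function theorem, every flat superconnection close to $\mathbb A$ is isomorphic to a member of the family with parameter close to $0$.

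(K2) By induction on the length of an artinian ring, the family is formally versal at each of its points.

**4.4. Torsors.** By Chevalley's theorem, $G$ is the stabilizer in some $GL_r$ of a line in a sum of tensor powers of $\mathbb C^r$. Equivalently, $G$ is the stabilizer in $GL_r\times\mathbb G_m$ of a vector in
$$W=\Bigl(\bigoplus_j(\mathbb C^r)^{\otimes m_j}\Bigr)\otimes\mathbb C,$$
where $\mathbb G_m$ scales the last factor. The orbit $O$ of this vector is a cone.

A $G$-torsor $P$ is thus the same as a triple $(E_P,L_P,\sigma)$. Here $E_P$ is a bundle of rank $r$, $L_P$ is a line bundle, and $\sigma$ is a section of $W(E_P,L_P)$ with values in $O$.

The ideal of $\overline O$ is generated by the components of finitely many maps $f_i(w)=p_i(w^{\otimes i})$, where $p_i$ is an equivariant endomorphism of $W^{\otimes i}$. By Schur–Weyl duality the $p_i$ are built from permutations of tensor factors. Hence the $f_i$ make sense for cohesive modules as well.

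Fix two classes $\mathcal B,\mathcal B'$ as in 3.1. Let $\mathcal B_G$ be the class of torsors $P$ with $E_P\in\mathcal B$ and $L_P\in\mathcal B'$.

**4.5. Proposition.** *There are a complex space $\overline S$, an open subset $S$, a compact subset $S^c\subset\overline S$, and $G$-torsors $P_s$ for $s\in S$, with the following properties. Call $s\in S$ good if $P_s\in\mathcal B_G$.*

*(a) For $s\in S$, the ring $\widehat{\mathcal O}_{S,s}$ is a power series ring over $R_{P_s}$.*

*(b) Every $P\in\mathcal B_G$ is isomorphic to $P_s$ for some $s\in S\cap S^c$.*

*(c) If an irreducible analytic subset $\Sigma\subset\overline S$ contains a good point, then good points are dense in $\Sigma$.*

*Proof.* Apply 4.2 to $\mathcal B$ and $\mathcal B'$, and take a pair of superconnections from the resulting compact sets. Let $S_0$ be the product of their Kuranishi spaces.

Let $S_1\subset S_0$ be the set where both modules represent vector bundles. Its complement is analytic. To see this, pull the family back to a resolution $T$ of $(S_0)_{\rm red}$, apply (B1) on $X\times T$, and use Remmert's proper mapping theorem.

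Apply the construction $W^{\otimes i}$ to the two families, take global sections, and transfer the differential to the harmonic forms at $0$. After shrinking $S_0$, we get finite free complexes $C_i$ on $S_0$. They come with holomorphic homotopy equivalences $\iota_s,\pi_s$, compatible with base change.

Over $S_1$ the fibres of $C_i$ have no cohomology in negative degrees. So the image of $d^{-1}:C_i^{-1}\to C_i^0$ is a subbundle there, of a fixed rank $\rho_i$. Let $\overline S$ be the space of pairs $(s,c)$, with $s\in S_0$ and $c$ in the fibre of $C_1^0$, such that
$$d_sc=0,\qquad\pi_sf_i(\iota_sc)\wedge\textstyle\bigwedge^{\rho_i}d_s^{-1}=0\quad\text{for all }i.$$
Over $S_1$ these equations say, scheme-theoretically, that $c$ represents a section $\sigma$ with values in $\overline O$.

Let $S$ be the part of $\overline S$ over $S_1$ where $\sigma$ takes values in $O$. Its complement in $\overline S|_{S_1}$ is again analytic by Remmert's theorem. The points of $S$ define torsors. This family is formally versal by (K2), since $c$ runs over all cocycles representing $\sigma$ and the coboundaries form a subbundle. This gives (a).

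By (K1) and compactness, finitely many spaces $S_0$, with a compact subset in each, account for all pairs $(E_P,L_P)$. Rescaling $\sigma$ does not change the torsor, so we may require $|c|\le1$. Taking the disjoint union of the corresponding spaces $\overline S$ gives (b).

For (c), note that $\Sigma\cap S$ is irreducible and dense in $\Sigma$. Let $T$ be a resolution of it. We have holomorphic families $E_t,L_t$ over the connected manifold $T$, and their Chern characters are constant.

We use the theorem of Demailly–Păun [DP, Thm. 0.9]. It says that in a family of compact Kähler manifolds over an irreducible base, outside a countable union of proper analytic subsets, the Kähler cones are invariant under parallel transport for the $(1,1)$-projection of the Gauss–Manin connection.

The class of 3.1 on $\mathbb P(E_t)$ is flat and of type $(1,1)$, hence parallel. It is Kähler for one value of $t$, and therefore for all nearby values. So it is Kähler outside a countable union of proper analytic subsets of $T$. The condition on $L_t$ depends only on $c_1(L_t)$. This proves (c). ∎

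## 5. The main theorem

**5.1. Theorem.** *Let $X$ be a compact Kähler manifold, $G$ a linear algebraic group and $P$ a holomorphic $G$-torsor on $X$. Then the Kuranishi space of $P$ is algebraic.*

**5.1.1. Corollary.** *The same holds if $X$ is a compact complex manifold bimeromorphic to a Kähler manifold.*

*Proof.* There is a modification $f:X'\to X$ with $X'$ Kähler. Since $\mathbf Rf_*\mathcal O_{X'}=\mathcal O_X$, the map $\mathfrak g_P\to\mathfrak g_{f^*P}$ is a quasi-isomorphism. Hence $R_P\cong R_{f^*P}$. ∎

**5.2. Proof of the theorem.** We show that the strata of $\overline S$ through a good point of $S^c$ become tame after multiplication by an affine space. The tool is the following lemma.

**5.2.1. Lemma.** *Let $T$ be a complex manifold with finitely many components, and let $\varphi:T\to\mathbb P^N$ be a holomorphic map of rank at most $\rho$. Suppose that $\varphi(T)=\varphi(K)$ for a compact set $K\subset T$. Then the Zariski closure of $\varphi(T)$ has dimension at most $\rho$.*

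*Proof.* For a form $Q$ of degree $m$, let $|Q|$ be the pull-back to $T$ of its Fubini–Study norm. Put $\|Q\|=\sup_T|Q|=\sup_K|Q|$.

Let $B\subset T$ be the nowhere dense analytic set where the rank of $\varphi$ drops. Each point of $K$ has a small coordinate neighbourhood $\Delta\times\Delta'$, with $\Delta$ a disc, such that $\partial\Delta\times\overline{\Delta'}$ misses $B$. The maximum principle therefore gives a compact set $K'\subset T\setminus B$ and a constant $C$ with
$$\|Q\|\le C^m\sup_{K'}|Q| .$$

By the rank theorem, there are finitely many polydiscs with the following properties:

- the concentric polydiscs of half the size cover $K'$;
- on each of them $\varphi$ has a lift $\widetilde\varphi$ to $\mathbb C^{N+1}$ which depends on at most $\rho$ coordinates and satisfies $1\le|\widetilde\varphi|\le2$.

Suppose that $Q\circ\widetilde\varphi$ vanishes to order $Am$ at all the centres. The Schwarz lemma gives
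$$\|Q\|\le(2^{1-A}C)^m\|Q\| .$$
For a fixed large $A$, this forces $Q$ to vanish on $\varphi(T)$. We have imposed $O(m^\rho)$ linear conditions on $Q$. So the Hilbert function of the Zariski closure is $O(m^\rho)$. ∎

**5.2.2. Comparing strata.** Choose $\mathcal B_G$ containing $P$, and take $\overline S$, $S$, $S^c$ from 4.5. Let $\Sigma_1,\dots,\Sigma_l$ be the strata of $\overline S$ which contain a good point of $S^c$. There are finitely many, because $S^c$ is compact.

Let $e_j$ be the embedding dimension of $\overline S$ at a general point of $\Sigma_j$. Fix any $e\ge\max e_j$, and put
$$Z_j=\overline S\times\mathbb C^{e-e_j},\qquad\Sigma_j'=\Sigma_j\times\mathbb C^{e-e_j}.$$

Let $t$ be a good point at which $\Sigma_j$ is smooth. By 4.5(b) there is a good point $t'\in S^c$ with $P_{t'}\cong P_t$. By 4.5(a) and 1.3, one of the germs $(S,t)$, $(S,t')$ is the product of the other with a smooth germ.

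Under this identification, the germ of $\Sigma_j$ corresponds to a branch of a stratum through $t'$. That stratum is one of our list, say $\Sigma_i$. Comparing generic embedding dimensions, we get an isomorphism
$$(Z_j,(t,0))\cong(Z_i,(t',0)) \tag{4}$$
which carries $\Sigma'_j$ onto a branch of $\Sigma'_i$.

**5.2.3. Tameness.** Fix $\nu$. Let $Y_j$ and $\varphi_j$ be the variety and the map which 2.2 assigns to $\Sigma'_j\subset Z_j$. The map $\varphi_j$ does not depend on the affine coordinates, so we regard it as a map on $\Sigma_j$. In the situation of (4) we have $Y_j=Y_i$, and the isomorphism identifies $\varphi_j$ with $\varphi_i$. In particular, their generic ranks agree.

Fix a variety $Y$ and an integer $\rho$. Consider those $j$ for which $Y_j=Y$ and $\varphi_j$ has generic rank $\rho$. Let $T$ be the disjoint union of resolutions of the graphs of these $\varphi_j$, and let $\varphi:T\to\mathbb P^N$ be the resulting holomorphic map. The preimage $K\subset T$ of $S^c$ is compact.

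Let $t$ be a good smooth point of one of these $\Sigma_j$, at which $\varphi_j$ is holomorphic. By (4), the point $(t',\varphi_j(t))$ lies on the closed graph of $\varphi_i$, and $i$ is among the indices under consideration. Hence $\varphi_j(t)\in\varphi(K)$.

Such points $t$ are dense by 4.5(c), and $\varphi(K)$ is closed. So $\varphi(T)=\varphi(K)$. By Lemma 5.2.1, the Zariski closure of the image of each of these $\varphi_j$ has dimension $\rho$.

Since $\nu$, $Y$ and $\rho$ were arbitrary, every $\Sigma'_j$ is tame in $Z_j$.

**5.2.4. End of the proof.** The number $e$ could be any sufficiently large integer. So for large $m$, all the sets $\Sigma_j\times\mathbb C^m$ are tame in the one space $\overline S\times\mathbb C^m$.

Choose $s\in S\cap S^c$ with $P_s\cong P$. Every stratum through $s$ is one of the $\Sigma_j$. By Proposition 2.3, the germ of $S\times\mathbb C^m$ at $(s,0)$ is algebraic. By 4.5(a), its completed local ring is a power series ring over $R_P$. So $R_P$ is algebraic by 1.3. ∎

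## 6. Application to deformation theory

Suppose that $H^0(X,\operatorname{ad}P)=0$. Then $R_P$ is the base of the universal deformation, and its continuous dual is the Lie homology $H_0^{\rm Lie}(\mathfrak g_P)$, as in [H, §5]. Theorem 5.1 says that for Kähler $X$ this homology is the coalgebra of distributions at a point of an algebraic scheme.

The germ of the moduli space of simple bundles at a point $[E]$ is the Kuranishi space of $E$. Taking $G=GL_r$, we obtain the following.

**6.1. Corollary.** *On a compact Kähler manifold, the moduli spaces of simple holomorphic vector bundles, and in particular of stable ones, are locally isomorphic to algebraic schemes. Whitney's singularity does not occur on them, even up to a smooth factor.*

The theorem also applies to some deformations of manifolds.

**6.2. Corollary.** *Let $X$ be a compact Kähler manifold with $H^0(X,T_X)=H^1(X,T_X)=0$, and let $f:Y\to X$ be a holomorphic $\mathbb P^m$-bundle. Then the Kuranishi space of the manifold $Y$ is algebraic.*

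*Proof.* Let $P$ be the associated $PGL_{m+1}$-torsor. Vertical vector fields give a map of dg Lie algebras $\mathfrak g_P\to\Omega^{0,*}(Y,T_Y)$. The complex $\mathbf Rf_*T_Y$ is an extension of $T_X$ by $\operatorname{ad}P$. So this map is bijective on $H^1$ and injective on $H^2$, and the two hulls are isomorphic. ∎

**6.3. Remark.** The estimates of Section 3 are made on a fixed manifold $X$. They do not decide algebraicity for Problems 1 and 2 of [H], in which an arbitrary compact Kähler manifold $X$ is itself deformed.
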